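\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\lin}{\mathrm{Ric}'}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
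\newcommand{\step}[2]{\smallskip\textbf{Step #1.} \textit{#2.}}

\begin{document}

\title[Linear waves on H\"older spacetimes]{Linear waves on H\"older spacetimes with lower curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that lower curvature bounds control the wave equation below Lipschitz regularity. In every dimension there is $\alpha<1$ with the following property. If the timelike Ricci curvature and the scalar curvature of a smooth spacetime are bounded from below, its retarded Green operator maps $H^{-1/2}$ to $H^{1/2}$, with local bounds that require control of the metric in $C^\alpha$ only. This covers all Einstein spacetimes. For general metrics, no such estimate holds for any $\alpha<1$. On H\"older limits of these spacetimes we deduce existence of $H^{1/2}$ solutions and uniqueness of finite energy solutions. For smooth limits we deduce convergence of the Green operators.

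In spacetime dimension at least four, neither curvature bound can be dropped, and $\alpha$ cannot be smaller than $2/3$, even under the strong and dominant energy conditions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We fix an integer $n\geq 2$ and put $d:=n+1$. Lorentzian metrics have signature $-,+,\dots,+$. Points of $\R^d$ are written $x=(t,x')$, and $\eta$ is the Minkowski metric.

\subsection*{Background}
McCann \cite{McC} and Mondino and Suhr \cite{MS} described lower bounds on the Ricci tensor in timelike directions by optimal transport. On this basis, Cavalletti and Mondino \cite{CM} and Braun \cite{Bra} defined timelike curvature-dimension conditions and measure-contraction properties for nonsmooth spaces, and proved stability and comparison theorems for them. Recent work treats Lipschitz metrics \cite{BS} and locally uniform limits of smooth metrics \cite{MRS}.

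In Riemannian signature, lower Ricci bounds control linear analysis as well as geometry. A central example is the theorem of Cheeger and Colding \cite{CC}, conjectured by Fukaya, that the spectrum of the Laplacian passes to limits. The Lorentzian theory has a calculus for a nonlinear elliptic operator, the $p$-d'Alembertian \cite{Octet}. We know of no result in it on solving the linear wave equation. Yet this equation governs test fields, and Clarke \cite{Cla} proposed to judge a singularity by whether it remains solvable there.

The general theory of the wave equation stops just below Lipschitz regularity. Lipschitz metrics admit energy estimates, see e.g.~\cite{SV}. Log-Lipschitz coefficients cause a loss of derivatives \cite{CL}. For Zygmund coefficients, Colombini, Del Santo, Fanelli, and M\'etivier \cite{CDFM} proved an estimate without loss at the particular regularity $H^{1/2}$. For every $\alpha<1$, on the other hand, Colombini, De Giorgi, and Spagnolo \cite{CDS} found $C^\alpha$ coefficients for which smooth data have no distributional solution. Uniqueness fails as well \cite{CJS}. Klainerman, Rodnianski, and Szeftel \cite{KRS} used the vacuum equations to obtain energy estimates for metrics that need not be Lipschitz, but under an $L^2$ bound on the full curvature tensor.

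\subsection*{Objective}
We show that one-sided curvature bounds move this barrier to a H\"older exponent below one. No norm of any derivative of the metric enters our estimate. We also determine which of the two curvature bounds are needed, and give a lower bound for the exponent.

\subsection*{Setting}
For a Lorentzian metric $g$ we write
\[
\fg^{ab}:=\sqrt{|\det g|}\,g^{ab},\qquad P_g:=\p_a\,\fg^{ab}\,\p_b=\sqrt{|\det g|}\;\Box_g .
\]
The operator $P_g$ is defined on $H^{1/2}_\loc$ as soon as $g\in C^\alpha$ with $\alpha>1/2$. For smooth $g$, let $\G_gf$ be the retarded solution of $P_gu=f$.

\begin{definition}\label{Def:curv}
Let $\kappa\geq0$. A smooth metric $g$ has \emph{curvature at least $-\kappa$} if
\[
\Ric_g(v,v)\geq-\kappa\,|g(v,v)|\quad\textnormal{for all timelike }v,\qquad\textnormal{and}\qquad \scal_g\geq-\kappa .
\]
\end{definition}

On globally hyperbolic spacetimes, the first inequality is equivalent to the condition $\mathrm{TCD}^*_p(-\kappa,d)$ of \cite{Bra}. Both inequalities hold on Einstein spacetimes, with $\kappa$ determined by the cosmological constant. In dimension four they also hold for solutions of the Einstein equations with Maxwell, Yang--Mills, or Vlasov matter, and with perfect fluids obeying $0\leq p\leq\rho/3$.

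For local statements we use the cylinders
\[
\Omega:=\{|t|<3,\ |x'|<8\},\qquad Q:=\{|t|<1,\ |x'|<1\}.
\]
If $g$ is uniformly close to $\eta$ on $\Omega$ and $f\in C_c^\infty(Q)$, then $\G_gf$ is defined on $\Omega$ and supported in $\{t\geq-1,\ |x'|\leq 1+3(t+1)/2\}$.

\subsection*{Contributions}
$\blacktriangleright$ Our main result is the following estimate.

\begin{theorem}\label{Th:main}
There are $\alpha=\alpha(n)<1$, $\delta>0$, and $C>0$ with the following property. Let $g$ be a smooth metric on $\Omega$ with curvature at least $-1$ and $\|g-\eta\|_{C^\alpha(\Omega)}\leq\delta$. Then every $f\in C_c^\infty(Q)$ satisfies
\begin{equation}\label{Eq:main}
\|\G_gf\|_{H^{1/2}(\Omega\cap\{t<2\})}\leq C\,\|f\|_{H^{-1/2}(\R^d)} .
\end{equation}
\end{theorem}

$\blacktriangleright$ Smallness can always be achieved by a dilation. This leads to a Lorentzian counterpart of spectral convergence for metrics on a fixed manifold.

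\begin{theorem}\label{Th:limit}
Let $M=\R\times\Sigma$, where $\Sigma$ is a closed $n$-manifold. Let $g_j$ be smooth metrics on $M$ with curvature at least $-\kappa$ that are bounded in $C^{\alpha(n)}_\loc$ and converge locally uniformly to a Lorentzian metric $g$. Suppose $\mathrm{d}t$ is timelike for $g$ and all $g_j$. Fix a compact set $S\subset M$ and a relatively compact open set $U\subset M$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item \textnormal{\textbf{Boundedness.}} On sources supported in $S$, the operators $\G_{g_j}\colon H^{-1/2}\to H^{1/2}(U)$ are bounded uniformly in $j$.
\item \textnormal{\textbf{Existence.}} For every compactly supported $f\in H^{-1/2}$, the equation $P_gu=f$ has a solution $u\in H^{1/2}_\loc$ vanishing for early times.
\item \textnormal{\textbf{Uniqueness.}} If $u\in H^1_\loc$ solves $P_gu=0$ and vanishes for early times, then $u=0$.
\item \textnormal{\textbf{Convergence.}} If $g$ is smooth, then on sources supported in $S$ we have $\G_{g_j}\to\G_g$ in the operator norm from $H^{-1/2}$ to $H^s(U)$, for every $s<1/2$.
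\end{enumerate}
\end{theorem}

$\blacktriangleright$ Two families of examples show the limits of this phenomenon.

\begin{theorem}\label{Th:sharp}
Let $n\geq3$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item For every $\alpha<2/3$ there are smooth metrics $g_j\to\eta$ in $C^\alpha(\Omega)$, with curvature at least $0$ and obeying the dominant energy condition, and $f,\varphi\in C_c^\infty(Q)$ such that $\sup_j|\int\varphi\,\G_{g_j}f|=\infty$.
\item There are smooth metrics $g_j$ with nonnegative timelike Ricci curvature that converge to $\eta$ in $C^\alpha(\Omega)$ for every $\alpha<1$, and for which the best constant in \eqref{Eq:main} tends to infinity.
\end{enumerate}
\end{theorem}

Thus the timelike curvature-dimension condition alone does not give \eqref{Eq:main} for any $\alpha<1$. Neither does the scalar curvature bound alone, see Remark \ref{Re:scal}. Together they do, and for $n\geq3$ the critical exponent lies in $[2/3,1)$.

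We do not determine this exponent; our proof gives a value very close to $1$. The classes in (ii) and (iii) of Theorem \ref{Th:limit} differ, and we do not claim uniqueness in $H^{1/2}$. We also do not treat synthetic spaces without a manifold structure.

$\blacktriangleright$ The proof of Theorem \ref{Th:main} rests on the following observation. The squared $H^{1/2}$ norm counts particles rather than energy, so it does not see blueshift. To leading order it changes only by pair creation, that is, through the integral $\int\fg^{ab}\p_aw\,\p_bw$ for the positive frequency part $w$ of the solution. At frequency $\lambda$, the direct bound for this integral is too large by a factor $\lambda^{1-\alpha}$. Any fixed power gain therefore suffices if $\alpha$ is close to $1$.

For two transversal waves, the integral only involves the linearized Einstein tensor. By measure contraction, the linearized Ricci tensor is almost nonnegative at small scales, and so it can be large only on a sparse set. By multilinear restriction theory, the two waves cannot both concentrate on that set. For two parallel waves, the integral involves a single null component of the metric. The two curvature bounds control its second derivative from opposite sides.

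\subsection*{Organization}
Section \ref{Sec:prel} collects the tools. Section \ref{Sec:lin} linearizes the curvature bounds, and Section \ref{Sec:pair} estimates pair creation on a flat background. Theorems \ref{Th:main} and \ref{Th:limit} are proved in Section \ref{Sec:Green}, and Theorem \ref{Th:sharp} in Section \ref{Sec:sharp}.

\section{Preliminaries}\label{Sec:prel}

\subsection{Conventions}
Up to the end of Section \ref{Sec:Green} we assume $\alpha\in[7/8,1)$. The constants $c$ and $C$, and those implied by $\lesssim$, depend on $n$ and on fixed cutoff functions, but not on $\alpha$. If a hypothesis contains implied constants, then multiplicative constants in the conclusion may depend on them, but exponents do not. We write $[h]_\alpha$ for the H\"older seminorm and $B_r$ for the ball $B(0,r)$. Frequencies are written $\zeta=(\zeta_0,\zeta')$. The \emph{spectrum} of a function is the support of its Fourier transform. We fix a smooth probability density $\psi$ supported in $B_{1/1000}$ and put $\psi_\sigma:=\sigma^{-d}\psi(\cdot/\sigma)$.

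\subsection{Linearized curvature}
Indices are moved with $\eta$, and $\Box:=\Box_\eta$. The linearized Ricci tensor of a symmetric tensor field $h$ is given by
\begin{equation}\label{Eq:lin}
2\,\lin[h]_{ab}=\p^c\p_ah_{bc}+\p^c\p_bh_{ac}-\Box h_{ab}-\p_a\p_b\tr h .
\end{equation}
For $g=\eta+h$ with $h$ uniformly small,
\begin{equation}\label{Eq:nonlin}
\Ric_g=\lin[h]+O(|h||\p^2h|+|\p h|^2),\qquad \fg=\eta^{-1}+h^*+O(|h|^2),
\end{equation}
where $(h^*)^{ab}:=-h^{ab}+\frac12(\tr h)\eta^{ab}$. The linearized Einstein tensor is $\E[h^*]$, where
\begin{equation}\label{Eq:E}
2\,\E[H]^{ab}:=\Box H^{ab}-\p^a\p_cH^{bc}-\p^b\p_cH^{ac}+\eta^{ab}\p_c\p_eH^{ce}.
\end{equation}
Fix a finite set $\mathcal V$ of vectors $(1,V)$ with $|V|\leq1/4$ whose squares span the symmetric tensors.

\begin{lemma}\label{Le:L1}
Let $a\geq0$. If $h$ is smooth and $\lin[h](v,v)\geq-a$ on $B(x,2r)$ for all $v\in\mathcal V$, then the mean of $|\lin[h]|$ over $B(x,r)$ is $\lesssim a+[h]_\alpha\,r^{\alpha-2}$.
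\end{lemma}

\begin{proof}
We have $|\lin[h]|\lesssim\sum_{v\in\mathcal V}(\lin[h](v,v)+2a)$. Integrate against a cutoff at scale $r$, replace $h$ by $h-h(x)$, and integrate by parts twice.
\end{proof}

\subsection{Measure contraction}
Let $\tau$ denote time separation. We use the Ricci bound only through the following d'Alembert comparison; see \cite{Octet} for a synthetic version.

\begin{lemma}\label{Le:comp}
Let $(M,g)$ be smooth and globally hyperbolic with timelike Ricci curvature at least $-\kappa$. Let $o\in M$ and $w:=-\tau(o,\cdot)^2/2$. Every nonnegative $f\in C_c^\infty(I^+(o))$ obeys
\[
\int\big[g(\nabla f,\nabla w)+(d+\kappa\,\tau(o,\cdot)^2/3)\,f\big]\dd\vol_g\geq0 .
\]
\end{lemma}

\begin{proof}
Off the cut locus, which is a null set, $x\in I^+(o)$ is the endpoint of a unique maximizing geodesic $s\mapsto Z_s(x)$, $s\in[0,1]$, from $o$. Its final velocity is $\nabla w(x)$. For $s>0$ the map $Z_s$ is injective, and its Jacobian is at least
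\[
J_s:=s\,\Big[\frac{\sinh(sa)}{\sinh a}\Big]^n,\qquad a:=\tau(o,x)\sqrt{\kappa/n},
\]
by Jacobi field comparison, see e.g.~\cite{TG}. This is the contraction inequality underlying the property $\mathrm{TMCP}(-\kappa,d)$ of \cite{Bra}. Hence $\int(f\circ Z_s)J_s\dd\vol_g\leq\int f\dd\vol_g$, with equality for $s=1$. Differentiate at $s=1$ and use $a\coth a\leq1+a^2/3$.
\end{proof}

\subsection{H\"older coefficients}
Multiplication by a $C^{3/4}$ function is bounded on $H^s$ for $|s|\leq1/2$. We also need a standard commutator estimate.

\begin{lemma}\label{Le:comm}
Let $k\in C^\alpha(\R^d)$, and let $m(\zeta)$ range over a bounded set of symbols of order zero. Then $[m(D),k]$ maps $H^{-1/2}$ to $H^{1/4}$, and $H^{-1/4}$ to $H^{1/2}$, with norm $\lesssim\|k\|_{C^\alpha}$.
\end{lemma}

\begin{proof}
Decompose $k$ and $f\in H^{-1/2}$ dyadically, and normalize both. Write $k_{\ll\lambda}$ for the part of $k$ at frequencies much below $\lambda$. Its gradient is $O(\lambda^{1-\alpha})$. So $[m(D),k_{\ll\lambda}]f_\lambda$ has $L^2$ norm $O(\lambda^{1/2-\alpha})$. The same bound holds for $[m(D),k_\lambda]f_{\lesssim\lambda}$, by estimating both terms of the commutator separately. These functions have spectrum in $\{|\zeta|\lesssim\lambda\}$, and $\alpha-1/2>1/4$. Summation gives the first claim, and duality the second.
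\end{proof}

\subsection{Multilinear restriction}
The next result is due to Bennett, Carbery, and Tao \cite[Thm.~1.16, Lem.~2.2]{BCT}.

\begin{theorem}\label{Th:BCT}
Let $k\geq2$. Let $S_1,\dots,S_k\subset\R^k$ be graphs, over unit balls in hyperplanes, of functions of $C^2$ norm at most $1$. Suppose $|\det(\nu_1,\dots,\nu_k)|\geq1/2$ for all unit normals $\nu_j$ of $S_j$. If $R\geq1$ and $f_j$ has spectrum within distance $1/R$ of $S_j$, then for every $\epsilon>0$,
\[
\|f_1\cdots f_k\|_{L^{2/(k-1)}(B_R)}\leq C_\epsilon\,R^{\epsilon-k/2}\,\|f_1\|_2\cdots\|f_k\|_2 .
\]
\end{theorem}

For a subspace $V\subset\R^d$, let $\pi$ be the Euclidean projection onto $V$. Let $Q_V$ be the matrix of $\eta|_V$ in a Euclidean orthonormal basis. Put
\begin{equation}\label{Eq:Gamma}
\Gamma(V,R):=\{\zeta:|\zeta|\lesssim1,\ |\eta(\zeta,\zeta)|+\dist(\zeta,V)\lesssim1/R\}.
\end{equation}

\begin{corollary}\label{Cor:BCT}
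Let $\dim V=k\geq2$, $S\geq2$, $R\geq S^C$, and $|Q_V^{-1}|\lesssim S$. Let $F_1,\dots,F_k$ be Hilbert space valued $L^2$ functions on $\R^d$ with spectra in $\Gamma(V,R)$. Suppose $|\det(\pi\zeta_1,\dots,\pi\zeta_k)|\gtrsim S^{-k}$ whenever each $\zeta_j$ lies in the spectrum of $F_j$. If $0\leq\mu\leq1$ has mean $\lesssim1/R$ over every ball of radius $R$, then
\[
\int\mu\prod_j|F_j|^{2/k}\lesssim S^C\,R^{-1/(2k)}\prod_j\|F_j\|_2^{2/k}.
\]
\end{corollary}

\begin{proof}
The normal of the cone $\{\eta(\zeta,\zeta)=0\}\subset V$ at $\zeta$ is $Q_V\zeta$. The relevant normals therefore have length and determinant $\gtrsim S^{-C}$. Split each spectrum into $S^C$ small pieces. For each choice of pieces, a linear map of distortion $S^C$ produces the situation of Theorem \ref{Th:BCT}. For scalar $F_j$, its conclusion thus holds on every translate of $V$, with an extra factor $S^C$.

By Bernstein's inequality, the squared $L^2$ norm of $F_j$ on such a translate is $\lesssim R^{k-d}\|F_j\|_2^2$. Integrating over the translates, we get for every ball $B$ of radius $R$
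\[
\Big\|\prod_j|F_j|^{2/k}\Big\|_{L^{k/(k-1)}(B)}\lesssim S^C\,R^{1/(2k)-d/k}\prod_j\|F_j\|_2^{2/k}.
\]
This extends to Hilbert space valued functions: apply it to independent Gaussian combinations of their components and take expectations.

Now use H\"older's inequality and $\|\mu\|_{L^k(B)}\lesssim R^{(d-1)/k}$. To sum over a cover of $\R^d$ by such balls, first multiply each $F_j$ by a Schwartz function adapted to $B$ with spectrum in $B_{1/R}$. Then use H\"older's inequality in the sum.
\end{proof}

\section{Linearized curvature bounds}\label{Sec:lin}

The error in \eqref{Eq:nonlin} is not controlled by a H\"older norm. We show that the curvature \emph{inequalities} can nevertheless be linearized. In Sections \ref{Sub:Ric} and \ref{Sub:scal} we work under the following assumption.

\begin{assumption}\label{Ass}
The number $\e>0$ is small. The metric $g=\eta+\e h$ is smooth on $B_3$ and has curvature at least $-\e^2$, and $\|h\|_{C^\alpha(B_3)}\leq1$.
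\end{assumption}

\subsection{Ricci curvature}\label{Sub:Ric}
Given $o\in B_1$, we compute $\tau$ and $w$ in the convex, globally hyperbolic region $o+\{|t|+|x'|/2<1/2\}$.

\begin{lemma}\label{Le:w}
If $x=(t,x')$ satisfies $|x'|\leq t/2$ and $0<t\leq1/10$, then
\[
w(o+x)=\frac12\,\eta(x,x)+\frac\e2\int_0^1h(o+sx)(x,x)\dd s+O(\e^{1+\alpha/2}).
\]
Off the cut locus, $\mathrm{d}w(o+x)=\eta(x,\cdot)+O(\e^{1/2})$.
\end{lemma}

\begin{proof}
Parametrize a maximizer from $o$ to $o+x$ by coordinate time, and let $(1,V)$ be its velocity. Let $I$ be a time interval on which the mean $V_I$ of $V$ satisfies $|V_I|\leq3/4$. Let $\bar g$ be the value of $g$ at a point of this segment, minus $C\e|I|^\alpha\,\mathrm{d}t^2$. Put $F(W):=[-\bar g((1,W),(1,W))]^{1/2}$. This function is uniformly concave on its domain.

The length of the segment is at most $\int_IF(V)$. The length of its chord is at least $|I|\,(F(V_I)-C\e|I|^\alpha)$. Since the segment is maximizing,
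\[
\frac1{|I|}\int_I|V-V_I|^2\lesssim\e|I|^\alpha .
\]
So the means of $V$ over the two halves of $I$ differ from $V_I$ by $O(\e^{1/2}|I|^{\alpha/2})$. These errors are summable under repeated bisection. By induction, all dyadic means are within $O(\e^{1/2})$ of $x'/t$, and hence so is $V$. This gives the claim on $\mathrm{d}w$.

The maximizer stays within $O(\e^{1/2})$ of its chord. So the values of $h$ along the two curves differ by $O(\e^{\alpha/2})$. Expand both lengths to first order in $\e$. The chord is the longer curve for $\eta$ and the shorter one for $g$, which gives the expansion of $w$.
\end{proof}

\begin{proposition}\label{Pr:Ric}
Let $v=(1,V)$ with $|V|\leq1/4$, and let $\varphi\in C_c^\infty(B_1)$ be nonnegative. Then
\[
\int\varphi\,\lin[h](v,v)\geq-C\e^{1/16}\,\|\varphi\|_{C^3}.
\]
\end{proposition}

\begin{proof}
Put $r:=\e^{1/16}$. Let $f$ be a smooth probability density on $B(rv,r^2)$ with $\|f\|_{W^{2,1}}\lesssim r^{-4}$. Define a linear functional by
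\[
\Lambda(k):=\int\Big[-\frac{\Box f(x)}2\int_0^1k(sx)(x,x)\dd s+(k^*)^{ab}\,x_b\,\p_af+\frac d2\,f\tr k\Big]\dd x .
\]
Insert Lemma \ref{Le:w} into Lemma \ref{Le:comp} with the test function $f(\cdot-o)$, and integrate the term $\eta(\mathrm{d}f,\mathrm{d}w)$ by parts. The terms of order zero in $\e$ cancel, and we get
\[
\Lambda(h(o+\cdot))\geq-C\e^{\alpha/2}r^{-4}\geq-Cr^3 .
\]
Hence $k:=\int\varphi(o)\,h(o+\cdot)\dd o$ satisfies $\Lambda(k)\geq-Cr^3\|\varphi\|_{C^3}$. Near the origin, $\|k\|_{C^3}\lesssim\|\varphi\|_{C^3}$.

We now compute $\Lambda(k)$ for this smooth $k$. It is the derivative at $\sigma=0$ of $\int f\,(d-\Box_{\tilde g}w)\dd\vol_{\tilde g}$, where $\tilde g=\eta+\sigma k$ and $w$ is based at the origin. Along the geodesic from $0$ to $x$, let $Y(s)$ be the Jacobi tensor with $Y(0)=0$ and $Y'(0)=\mathrm{Id}$. Put $\theta:=\tr(Y'Y^{-1})$. Then $\Box_{\tilde g}w(x)=\theta(1)$. The first variation $\dot\theta$ obeys the linearized Raychaudhuri equation $\dot\theta'+2\dot\theta/s=-\lin[k](sx)(x,x)$. Therefore
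\[
\Lambda(k)=\int f(x)\int_0^1s^2\,\lin[k](sx)(x,x)\dd s\dd x=\frac{r^2}3\,\lin[k](0)(v,v)+O(r^3\|\varphi\|_{C^3}).
\]
Since $\lin[k](0)=\int\varphi\,\lin[h]$, the claim follows.
\end{proof}

\subsection{Scalar curvature}\label{Sub:scal}
The next proof shows that high frequencies do not contribute to the scalar curvature. Under derivative bounds, this is the tracelessness of backreaction \cite{Bur,GW}. The mollification argument is in the spirit of \cite{CET}.

\begin{proposition}\label{Pr:scal}
There is $\alpha_0<1$, depending only on $n$, such that if $\alpha\geq\alpha_0$, every nonnegative $\varphi\in C_c^\infty(B_1)$ satisfies
\[
\int\varphi\,\tr\lin[h]\geq-C\e\,\|\varphi\|_{C^2}.
\]
\end{proposition}

\begin{proof}
Put $g_\sigma:=\psi_\sigma*g$ for $0<\sigma\leq1$.

\step{1}{Curvature of the mollified metric} We claim that for some $c=c(n)>0$,
\begin{equation}\label{Eq:L1}
\|\Ric_{g_\sigma}\|_{L^1(B_1)}\lesssim\e\,\sigma^{\alpha-2+c}.
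\end{equation}
We may assume $\sigma$ is small. Let $r:=\sigma^{1-c}$ and $x\in B_1$. After a linear change of coordinates close to the identity, $g(x)=\eta$. After a further dilation by $4r$ around $x$, Assumption \ref{Ass} holds with $C\e r^\alpha$ in place of $\e$. The mollifier becomes a probability density of $C^3$ norm $\lesssim\sigma^{-c(d+3)}$. Undoing the dilation, Proposition \ref{Pr:Ric} gives
\[
\lin[g_\sigma](v,v)\geq-C\e\,r^{\alpha-2}\cdot r^{\alpha/16}\sigma^{-c(d+3)}\quad\textnormal{on }B(x,2r)\textnormal{ for }v\in\mathcal V .
\]
The last factor is at most $1$ if $c$ is small. By Lemma \ref{Le:L1}, the mean of $|\lin[g_\sigma]|$ over $B(x,r)$ is $\lesssim\e r^{\alpha-2}\leq\e\sigma^{\alpha-2+c}$. On this ball, the error in \eqref{Eq:nonlin} is $O(\e^2r^\alpha\sigma^{\alpha-2})$, which is smaller. Covering $B_1$ by such balls proves \eqref{Eq:L1}.

\step{2}{Variation of the Einstein--Hilbert action} Normalize $\|\varphi\|_{C^2}=1$ and put
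\[
S(\sigma):=\int\varphi\,\scal_{g_\sigma}\dd\vol_{g_\sigma}-\int\varphi\,\tr\lin[g_\sigma].
\]
The tensor $k:=\p_\sigma g_\sigma$ and the Christoffel symbols of $g_\sigma$ are $O(\e\sigma^{\alpha-1})$. The derivative of the first integral is
\[
\int\big[\nabla^a\nabla^b\varphi-g_\sigma^{ab}\,\Box_{g_\sigma}\varphi-\varphi\,(\Ric^{ab}-\tfrac12\scal\,g_\sigma^{ab})\big]\,k_{ab}\dd\vol_{g_\sigma},
\]
with all quantities formed from $g_\sigma$. The derivative of the second integral is $\int(\p^a\p^b\varphi-\eta^{ab}\Box\varphi)\,k_{ab}$. By \eqref{Eq:L1},
\[
|S'(\sigma)|\lesssim\e^2\,(\sigma^{2\alpha-2}+\sigma^{2\alpha-3+c}).
\]
For $\alpha\geq\alpha_0:=1-c/4$, the integral of this over $(0,1)$ is $O(\e^2)$. Also $S(1)=O(\e^2)$ by \eqref{Eq:nonlin}. Letting $\sigma\to0$ and using $\scal_g\geq-\e^2$ proves the claim.
\end{proof}

From now on we assume $\alpha\geq\alpha_0$.

\subsection{Admissible tensors}
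The following definition records what Section \ref{Sec:pair} needs.

\begin{definition}\label{Def:adm}
A symmetric tensor field $H^{ab}$ on $\R^d$ is \emph{$(L,R)$-admissible} if $|H|+|\E[H]|\lesssim1$ and the following hold.
\begin{enumerate}[label=\textnormal{\alph*.}]
\item The mean of $|\E[H]|$ over every ball of radius $s\in[1,R]$ is $\lesssim1/s$.
\item Let $\ell=(1,\omega)$ be a covector with $|\omega|=1$. If $f\in L^1$ has spectrum in
\[
T_\ell:=\{\zeta_0\geq1/32,\ |\zeta|\leq8,\ |\zeta-\zeta_0\ell|\leq100\,L^{-2}\},
\]
then $|\int H(\ell,\ell)f|\lesssim L^{-1}\|f\|_1$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{Pr:adm}
There is $C_2=C_2(n)\geq2$ with the following property. Let $L$ be large, $R\geq L^2$, and $0<\e\leq R^{-C_2}$. Let $h$ be defined on $\R^d$ with $h(0)=0$ and $[h]_\alpha\leq1$. Suppose $\eta+\e h$ is smooth with curvature at least $-\e^2$ on $B(0,R^{C_2})$. Let $\phi$ and $\Pi$ range over a bounded set of Schwartz functions with spectrum in $B_{10}$, and let $\int\Pi=0$. Then
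\[
H:=\phi(\cdot/R)\,(\Pi*h^*)
\]
is $(L,R)$-admissible.
\end{proposition}

\begin{proof}
Put $T:=R^3$.

\step{1}{Linear inequalities} Let $\varphi\geq0$ be supported in $B_T$ with $\|\varphi\|_{C^3}\lesssim1$. Let $|v|\leq3$ and $\eta(v,v)\leq-1/T$. We claim
\begin{equation}\label{Eq:ineq}
\int\varphi\,\lin[h](v,v)\geq-C/T,\qquad\int\varphi\,\tr\lin[h]\geq-C/T .
\end{equation}
Apply a Lorentz transformation of norm $\lesssim T^{1/2}$ making $v$ vertical, and then a dilation by $T^2$. Now $\varphi$ is supported in $B_1$, and Assumption \ref{Ass} holds with $\e T^4$ in place of $\e$. By Propositions \ref{Pr:Ric} and \ref{Pr:scal}, both integrals in \eqref{Eq:ineq} are at least $-C\e^{1/16}T^C$. This proves \eqref{Eq:ineq} if $C_2$ is large.

\step{2}{Property a} The function $\Pi*h$ and its derivatives are bounded. So $H$ is bounded, and $\E[H]=\phi(\cdot/R)\,\E[\Pi*h^*]+O(1/R)$. The tensor $\lin[\psi*h]$ is bounded on $\R^d$. By \eqref{Eq:ineq} and Lemma \ref{Le:L1}, its norm has mean $\lesssim1/s$ over every ball of radius $s\in[1,R]$ in $B(0,4R^2)$.

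Since $|\hat\psi|\geq1/2$ on $B_{400}$, we can write $\Pi=\Pi'*\psi$ with $\Pi'$ a Schwartz function. Property a.\ follows for balls meeting $B(0,R^2)$. On all other balls, $|\phi(\cdot/R)|\lesssim1/R$.

\step{3}{Property b} Put $\theta:=L^{-2}$ and
\[
\Psi(t,x'):=\theta^n\,\psi(t+\omega\cdot x',\theta x'),\qquad q:=\p_t^2(\Psi*h).
\]
The bound $[h]_\alpha\leq1$ gives $|q|\lesssim1$ and $\p_a\p_b(\Psi*h)=\ell_a\ell_b\,q+O(\theta)$. Let $\ell^\sharp=(-1,\omega)$ and $v:=(-1-1/L,\omega)$. Then $\ell(v)=-1/L$ and $\eta(v,v)\leq-2/L$. Since $\ell$ is null, \eqref{Eq:lin} yields
\begin{align*}
\tr\lin[\Psi*h]&=q(\ell^\sharp,\ell^\sharp)+O(L^{-2}),\\
\lin[\Psi*h](v,v)&=-L^{-1}q(\ell^\sharp,\ell^\sharp)+O(L^{-2}).
\end{align*}
The signs are opposite. So the two inequalities \eqref{Eq:ineq} imply $|q(\ell^\sharp,\ell^\sharp)|\lesssim1/L$ on $B(0,2R^2)$.

The spectrum of $\phi(\cdot/R)f$ lies in a slight enlargement of $T_\ell$, on which $|\hat\Psi|\geq1/2$. We can thus invert $\zeta_0^2\hat\Psi$ there. Since $h^*(\ell,\ell)=-h(\ell^\sharp,\ell^\sharp)$, this gives
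\[
\int H(\ell,\ell)f=\int\phi(\cdot/R)\,f\;\big(k*q(\ell^\sharp,\ell^\sharp)\big),
\]
where the kernel $k$ has bounded $L^1$ norm and decays rapidly beyond distance $1/\theta\leq R$. The factor multiplying $f$ is $O(1/L)$ everywhere.
\end{proof}

\section{Pair creation}\label{Sec:pair}

\subsection{Transversal waves and sparse weights}
The next lemma is proved by the broad--narrow decomposition of Bourgain and Guth \cite{BG}. Luc\`a and Rogers \cite{LR} applied this method to fractal measures; see \cite{CHL} for weighted estimates on the cone. Transversality is essential here, since a single wave can concentrate along a null hyperplane.

\begin{lemma}\label{Le:weight}
There is $C_0=C_0(n)$ with the following property. Let $K\geq2$ and $R\geq K^{C_0}$. Let $0\leq\mu\leq1$ have mean $\lesssim1/s$ over every ball of radius $s\in[1,R]$. Let $u,v\in L^2$ have spectra in $\Gamma(\R^d,R)$, and suppose
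\begin{equation}\label{Eq:sep}
|\eta(\zeta,\xi)|\gtrsim1/K
\end{equation}
for all $\zeta$ in the spectrum of $u$ and $\xi$ in the spectrum of $v$. Then
\[
\int\mu\,|uv|\lesssim K^{-1}\|u\|_2\,\|v\|_2 .
\]
\end{lemma}

\begin{proof}
We may assume $K$ is large and $u,v\neq0$. Put $K_k:=K^{A^k}$ and $C_0:=A^d$, where $A\geq4$ is chosen below. We prove by induction on $k$ that
\begin{equation}\label{Eq:ind}
\int\mu\,|uv|\lesssim K^{-1}\big(\|u\|_2^2+\|v\|_2^2\big)
\end{equation}
whenever \eqref{Eq:sep} holds and both spectra lie in $\Gamma(V,K_k)$ with $\dim V=k$. The implied constants in \eqref{Eq:Gamma} and \eqref{Eq:sep} are arbitrary at each stage. The case $k=d$ gives the lemma by homogeneity.

\step{1}{Nondegeneracy} Take $\zeta$ and $\xi$ in the two spectra. By \eqref{Eq:sep}, one of the bounded vectors $\pi(\zeta\pm\xi)$ has Minkowski square at most $-c/K$. So $Q_V$ has an eigenvalue at most $-c/K$. Its other eigenvalues equal $1$, since $Q_V$ is a rank one perturbation of the identity. Hence $|Q_V^{-1}|\lesssim K$.

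If $k=1$, then $|\zeta|\gtrsim1/K$ gives $|\eta(\zeta,\zeta)|\gtrsim K^{-3}$. This is impossible in $\Gamma(V,K_1)$, so the case $k=1$ is void.

\step{2}{Localization} Let $k\geq2$ and $S:=K_{k-1}$. Cut the spectra of $u$ and $v$ along a grid of side $1/S$, and call the resulting $O(S^d)$ functions $f_b$. Let $\phi$ be a real Schwartz function with spectrum in $B_1$ and $\int\phi^2=1$. For $z\in\R^d$ put
\[
\phi_z:=\phi\Big(\frac{\cdot-z}S\Big),\qquad\omega_z:=\Big(1+\frac{|\cdot-z|}S\Big)^{-2d},\qquad a_b(z)^2:=\int|f_b|^2\,\omega_z .
\]
Then
\[
\int\mu\,|uv|=S^{-d}\iint\mu\,|\phi_zu|\,|\phi_zv|\dd x\dd z,\qquad S^{-d}\int\sum_ba_b^2\dd z\lesssim\|u\|_2^2+\|v\|_2^2 .
\]

Let $a:=\max_ba_b$, and call $b$ \emph{significant} at $z$ if $a_b(z)\geq S^{-2d}a(z)$. Pick a point $\zeta_b$ in the spectrum of each $f_b$. Choose significant $b_1,\dots,b_k$ maximizing $|\det(\pi\zeta_{b_1},\dots,\pi\zeta_{b_k})|$. If this determinant is nonzero, Cramer's rule writes every significant $\pi\zeta_b$ as a combination of these vectors with coefficients in $[-1,1]$. Compare the least singular value of this matrix with a large multiple of $1/S$. One of the following two cases occurs.
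\begin{itemize}
\item The point $z$ is \emph{narrow}: all significant spectra lie within $O(1/S)$ of a subspace $V'\subset V$ of dimension $k-1$.
\item The point $z$ is \emph{broad}: $|\det(\pi\zeta_1,\dots,\pi\zeta_k)|\gtrsim S^{-k}$ for all $\zeta_j$ in the spectra of the $f_{b_j}$.
\end{itemize}

\step{3}{Narrow points} The spectra of the functions $\phi_zf_b$ have bounded overlap. So any partial sum of them has squared $L^2$ norm $\lesssim\sum_ba_b^2$. The insignificant parts of $\phi_zu$ and $\phi_zv$ have norm $\lesssim S^{-d}a$. The significant parts have spectra in $\Gamma(V',K_{k-1})$ and still satisfy \eqref{Eq:sep}. By the induction hypothesis,
\[
\int\mu\,|\phi_zu|\,|\phi_zv|\dd x\lesssim K^{-1}\sum_ba_b(z)^2 .
\]
The narrow points thus contribute at most the right-hand side of \eqref{Eq:ind}.

\step{4}{Broad points} Since $f_b$ has bounded spectrum, $|f_b|^2\lesssim a_b(z)^2/\omega_z$. At a broad point we therefore have
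\[
\int\mu\,|\phi_zu|\,|\phi_zv|\dd x\lesssim S^C\,\bar\mu(z)\prod_{j=1}^ka_{b_j}(z)^{2/k},\qquad\bar\mu(z):=\frac{\int\mu\,\omega_z}{\int\omega_z}.
\]
As an average of translates of $\mu$, the weight $\bar\mu$ obeys the same bounds as $\mu$. Moreover, $a_b(z)$ is the norm of $F_b(z):=f_b(z+\cdot)$ in $L^2(\omega_0\dd x)$, and $F_b$ has the same spectrum as $f_b$.

Apply Corollary \ref{Cor:BCT} at the scale $K_k=S^A$ to each of the $O(S^{dk})$ possible tuples. The broad points contribute $\lesssim S^{C-A/(2k)}(\|u\|_2^2+\|v\|_2^2)$. Choosing $A$ large proves \eqref{Eq:ind}.
\end{proof}

\subsection{The bilinear estimate}

\begin{proposition}\label{Pr:pair}
There is $C_1=C_1(n)\geq2$ with the following property. Let $L$ be large, let $R:=L^{C_1}$, and let $H$ be $(L,R)$-admissible. Let $u,v\in L^2$ have spectra in $\{\zeta_0\geq|\zeta|/8,\ 1/(8L)\leq|\zeta|\leq4\}$, with $|\zeta|\geq1/4$ on the spectrum of $u$. Put $\|u\|_*:=\|u\|_2+R\,\|\Box u\|_2$. Then
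\[
\Big|\int H^{ab}\,\p_au\,\p_bv\Big|\lesssim L^{-1}\|u\|_*\,\|v\|_* .
\]
\end{proposition}

\begin{proof}
The part of $u$ with spectrum in $\{|\zeta_0-|\zeta'||\geq R^{-1/2}\}$ has norm $\lesssim LR^{-1/2}\|u\|_*$, and likewise for $v$. We discard these parts. Partition the unit sphere of $\R^n$ into cells of diameter comparable to $L^{-2}$ and at most $L^{-2}$. Split $u=\sum_ju_j$ and $v=\sum_kv_k$ according to the direction of $\zeta'$.

\step{1}{Parallel waves} Suppose the cells $j$ and $k$ have distance at most $L^{-2}$. Let $\ell=(1,\omega)$ with $\omega$ in cell $j$. Then $\|\p_au_j-\ell_a\p_tu_j\|_2\lesssim L^{-2}\|u_j\|_2$, and similarly for $v_k$. The product $\p_tu_j\,\p_tv_k$ has spectrum in $T_\ell$. By property b., this pair contributes $\lesssim L^{-1}\|u_j\|_2\|v_k\|_2$. Each cell has boundedly many such neighbors, so we can sum by the Cauchy--Schwarz inequality.

\step{2}{Transversal waves} For the $O(L^{4n})$ remaining pairs, $|\eta(\zeta,\xi)|\gtrsim L^{-5}$ on the two spectra. Integrating \eqref{Eq:E} by parts gives the identity
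\begin{equation}\label{Eq:null}
\int\E[H]^{ab}\,\p_aU\,\p_bV=\int H^{ab}\big[\p_a\p_cU\,\p_b\p^cV-\tfrac12\,\Box U\,\p_a\p_bV-\tfrac12\,\Box V\,\p_a\p_bU\big].
\end{equation}
Choose a kernel $m(y,y')$ of $L^1$ norm $\lesssim L^C$ such that
\[
\iint m(y,y')\,e^{i(\zeta\cdot y+\xi\cdot y')}\dd y\dd y'=-\frac1{\eta(\zeta,\xi)}
\]
on the product of the two spectra. Take $U=u_j(\cdot+y)$ and $V=v_k(\cdot+y')$ in \eqref{Eq:null} and integrate against $m$. The first term on the right becomes $\int H^{ab}\p_au_j\,\p_bv_k$. The other two are $O(L^CR^{-1/2})\,\|u_j\|_2\|v_k\|_2$.

By property a.\ and Lemma \ref{Le:weight}, the left-hand side is $O(L^CK^{-1})\,\|u_j\|_2\|v_k\|_2$, provided $K\geq L^5$ and $R^{1/2}\geq K^{C_0}$. Choose $K$ to be a large power of $L$, and then choose $C_1$.
\end{proof}

\section{The retarded Green operator}\label{Sec:Green}

\subsection{The uniform estimate}

\begin{proof}[Proof of Theorem \ref{Th:main}]
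We may assume $f$ is real.

\step{1}{Extension} Replace $g$ by its composition with the nearest point projection of $\R^d$ onto $\{|t|\leq2,\ |x'|\leq7\}$. The new metric is Lipschitz, satisfies $\|g-\eta\|_{C^\alpha(\R^d)}\leq\delta$, and is independent of $t$ for $t\geq2$. Its retarded solution $u$ agrees with the old one for $t<2$, and has conserved energy for $t\geq2$. Hence $v:=e^{-t}u$ lies in $H^1(\R^d)$.

Write $P:=P_g$ and $N:=\|v\|_{H^{1/2}}+\|f\|_{H^{-1/2}}$. Then
\begin{equation}\label{Eq:v}
Pv-2\p_tv-v=F,\qquad\|F\|_{H^{-1/2}}\lesssim\|f\|_{H^{-1/2}}+\delta N .
\end{equation}
By Lemma \ref{Le:comm}, symbols $m$ of order zero satisfy
\begin{equation}\label{Eq:Pm}
\|[P,m(D)]v\|_{H^{-3/4}}\lesssim\delta N,\qquad\|P\,m(D)v\|_{H^{-3/4}}\lesssim N .
\end{equation}

\step{2}{Reduction to pair creation} Let $m_+$ be a real symbol of order zero that is supported in $\{\zeta_0\geq|\zeta|/4,\ |\zeta|\geq1\}$ and equals $1$ on $\{\zeta_0\geq|\zeta|/2,\ |\zeta|\geq2\}$. Put $w:=m_+(D)v$ and $v_e:=v-w-\bar w$.

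On the spectrum of $v_e$, the symbol $(\zeta_0-i)^2-|\zeta'|^2$ of $\Box-2\p_t-1$ has modulus $\gtrsim1+|\zeta|^2$. The operator $P-\Box\colon H^1\to H^{-1}$ has norm $O(\delta)$. So \eqref{Eq:v} and \eqref{Eq:Pm} give
\begin{equation}\label{Eq:ell}
\|v_e\|_{H^1}\lesssim\|f\|_{H^{-1/2}}+\delta N .
\end{equation}

Let $\chi$ be a real odd symbol of order zero with $\zeta_0\chi\geq0$ and $\chi=1$ on the support of $m_+$. The operator $X:=i\chi(D)$ is real and skew-adjoint, and $\int\p_tv\,Xv\gtrsim\|w\|_{H^{1/2}}^2$. Pairing \eqref{Eq:v} with $Xv$ gives
\[
2\int\p_tv\,Xv=-\frac12\,B(v,v)-\int F\,Xv,\qquad B(v_1,v_2):=\int\p_av_1\,[\fg^{ab},X]\,\p_bv_2 .
\]
The form $B$ is symmetric. Since $Xw=iw$ and $X\bar w=-i\bar w$, we have $B(w,\bar w)=0$ and $B(w,w)=2iI$, where
\[
I:=\int\fg^{ab}\,\p_aw\,\p_bw .
\]
By Lemma \ref{Le:comm} and \eqref{Eq:ell}, the terms of $B(v,v)$ containing $v_e$ are $O(\delta N^2)$. Therefore
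\begin{equation}\label{Eq:red}
N^2\lesssim\|f\|_{H^{-1/2}}\,N+\delta N^2+|I| .
\end{equation}

\step{3}{Dyadic decomposition} Write $w=\sum_\lambda w_\lambda$, where $\lambda\geq1$ is dyadic and $w_\lambda$ has spectrum in $\{\lambda/2\leq|\zeta|\leq2\lambda\}$. Then $I=\sum_\lambda I_\lambda$ with
\[
I_\lambda:=\int\fg^{ab}\,\p_aw_\lambda\,\p_b\Big(w_\lambda+2\sum_{\mu<\lambda}w_\mu\Big).
\]
The product of the two waves has spectrum in $\{\zeta_0\geq\lambda/8,\ |\zeta|\leq4\lambda\}$. So we may replace $\fg$ by $H_\lambda:=\hat\Pi(D/\lambda)\fg$, for a fixed even function $\hat\Pi\in C_c^\infty(B_5\setminus\{\zeta_0=0\})$. Since $|H_\lambda|\lesssim\delta\lambda^{-\alpha}$,
\begin{equation}\label{Eq:triv}
|I_\lambda|\lesssim\delta\,\lambda^{1-\alpha}N^2 .
\end{equation}

Put $c_0:=1/(4C_1C_2)$, $L:=\lambda^{c_0}$, and $R:=L^{C_1}$, so that $R^{C_2}=\lambda^{1/4}$. We will show that for large $\lambda$,
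\begin{equation}\label{Eq:gain}
|I_\lambda|\lesssim L^{-1/2}\,\lambda^{1-\alpha}N^2 .
\end{equation}
The terms with $\mu\leq\lambda/L$ obey this bound by the Cauchy--Schwarz inequality. Let $w'$ be what remains of the second wave after removing them. Then
\begin{equation}\label{Eq:L2}
\|w_\lambda\|_2\lesssim\lambda^{-1/2}N,\qquad\|w'\|_2\lesssim L^{1/2}\lambda^{-1/2}N .
\end{equation}

Let $\fg_\lambda$ be a smooth truncation of $\fg$ to frequencies at most $\lambda$, and put $P_\lambda:=\p_a\fg_\lambda^{ab}\p_b$. We have $|\fg-\fg_\lambda|\lesssim\lambda^{-\alpha}$ and $|\p\fg_\lambda|\lesssim\lambda^{1-\alpha}\leq\lambda^{1/8}$. For $W\in\{w_\lambda,w'\}$, the function $P_\lambda W$ has spectrum in $B_{3\lambda}$. Hence \eqref{Eq:Pm} gives
\begin{equation}\label{Eq:W}
\|\p W\|_2\lesssim\lambda^{1/2}N,\qquad\|P_\lambda W\|_2\lesssim\lambda^{3/4}N .
\end{equation}
The energy identity for $P_\lambda$, integrated from $t=-\infty$, now yields
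\begin{equation}\label{Eq:slice}
\sup_t\|\p w_\lambda(t)\|_{L^2(\R^n)}^2\lesssim\lambda^{1/8}\|\p w_\lambda\|_2^2+\|P_\lambda w_\lambda\|_2\,\|\p w_\lambda\|_2\lesssim\lambda^{5/4}N^2 .
\end{equation}

\step{4}{The region where the metric was changed} Let $\phi$ be a real Schwartz function with spectrum in $B_1$ and $\int\phi^3=1$. Put $r:=R/\lambda\leq\lambda^{-3/4}$ and $\phi_z:=\phi((\cdot-z)/r)$. It remains to estimate
\begin{equation}\label{Eq:loc}
r^{-d}\iint\phi_z^3\,H_\lambda^{ab}\,\p_aw_\lambda\,\p_bw'\dd x\dd z .
\end{equation}
Let $Z$ be the set of $z$ within distance $\lambda^{-1/2}$ of the support of $v$ that satisfy $t(z)\leq2-\lambda^{-1/2}$.

Consider the points $z\notin Z$. Up to an error $O(\lambda^{-1}N^2)$, only those $x$ contribute that have distance at least $\lambda^{-1/2}/2$ from the support of $v$, or satisfy $t\geq2-2\lambda^{-1/2}$. On the first set, $\p w_\lambda$ has $L^2$ norm $O(\lambda^{-10}N)$. On $\{t\geq2+\lambda^{-1/2}\}$ we have $H_\lambda=O(\lambda^{-10})$, because $g$ is stationary for $t\geq2$. On the remaining slab $\{|t-2|\leq2\lambda^{-1/2}\}$, the $L^2$ norm of $\p w_\lambda$ is $O(\lambda^{3/8}N)$ by \eqref{Eq:slice}. So the points $z\notin Z$ contribute $O(\lambda^{-1/8}\lambda^{1-\alpha}N^2)$, which is within \eqref{Eq:gain}.

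\step{5}{Blow-up} Fix $z\in Z$. On $B(z,\lambda^{-1/2})$ the metric is the original one. Choose a linear map $A=\mathrm{Id}+O(\delta)$ with $A^*g(z)=\eta$. Substitute $x=z+Ay/\lambda$ and put
\[
\e:=\lambda^{-\alpha},\qquad h(y):=\e^{-1}\big(A^*g(x)-\eta\big).
\]
Then $h(0)=0$ and $[h]_\alpha\leq1$. On $B(0,\lambda^{1/4})$, the metric $\eta+\e h$ has curvature at least $-\lambda^{-2}\geq-\e^2$. By \eqref{Eq:nonlin}, in the new coordinates
\[
\phi_zH_\lambda=\e H+O(\e^2R^2),
\]
with $H$ of the form treated in Proposition \ref{Pr:adm}. So $H$ is $(L,R)$-admissible.

The functions $\phi_zw_\lambda$ and $\phi_zw'$ satisfy the spectral hypotheses of Proposition \ref{Pr:pair}. Returning to the variable $x$, we obtain
\[
\Big|\int\phi_zH_\lambda^{ab}\,\p_a(\phi_zw_\lambda)\,\p_b(\phi_zw')\dd x\Big|\lesssim L^{-1}\lambda^{2-\alpha}\,\|w_\lambda\|_z\,\|w'\|_z,
\]
where
\[
\|W\|_z:=\|\phi_zW\|_2+R\lambda^{-2}\,\|\fg^{ab}(z)\,\p_a\p_b(\phi_zW)\|_2 .
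\]
Up to a weight decaying rapidly away from $B(z,r)$, the function in the last norm is bounded by
\[
|P_\lambda W|+r^\alpha|\p^2W|+(\lambda^{1-\alpha}+r^{-1})|\p W|+r^{-2}|W| .
\]
Since $r^\alpha\leq1/R$, \eqref{Eq:W} gives $r^{-d}\int\|W\|_z^2\dd z\lesssim\|W\|_2^2+\lambda^{-1}N^2$.

Moving two factors $\phi_z$ inside the derivatives in \eqref{Eq:loc} costs $O(R^{-1}\lambda^{2-\alpha})\|w_\lambda\|_2\|w'\|_2$ in total. The Cauchy--Schwarz inequality in $z$ and \eqref{Eq:L2} now prove \eqref{Eq:gain}.

\step{6}{Conclusion} Fix $\alpha:=\max\{7/8,\ \alpha_0,\ 1-c_0/4\}$. Use \eqref{Eq:triv} for $\lambda\leq\lambda_0$ and \eqref{Eq:gain} for $\lambda>\lambda_0$. This gives
\[
|I|\lesssim(\delta\lambda_0+\lambda_0^{-c_0/4})\,N^2 .
\]
Choose $\lambda_0$ large and then $\delta$ small. Then \eqref{Eq:red} yields $N\lesssim\|f\|_{H^{-1/2}}$.
\end{proof}

\subsection{Stability}

\begin{proof}[Proof of Theorem \ref{Th:limit}]
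(i) Fix a compact time slab containing $S$ and $U$. Around each of its points, choose coordinates in which $x^0$ is an increasing affine function of $t$ and $g=\eta$ at the center. After a dilation, a constant multiple of $g_j$ satisfies the hypotheses of Theorem \ref{Th:main} for all large $j$. Finitely many of the corresponding cylinders $Q$ cover the slab. By a partition of unity there is $r>0$ such that, for sources supported in $\{t_0\leq t\leq t_0+r\}$, the solution $u$ is uniformly controlled in $H^{1/2}$ up to time $t_0+3r$.

Let $\chi(t)$ pass from $0$ to $1$ within $(t_0+r,t_0+2r)$. Then $\chi u$ is the retarded solution with source $[P_{g_j},\chi]u$. This source is controlled in $H^{-1/2}$ and supported in the next slab. Finitely many such steps prove (i).

(ii) By interpolation, $\fg_j\to\fg$ in $C^{3/4}_\loc$. Hence, locally,
\begin{equation}\label{Eq:conv}
\|P_{g_j}-P_g\|_{H^{1/2}\to H^{-3/2}}\to0 .
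\end{equation}
By (i), a subsequence of $\G_{g_j}f$ converges weakly in $H^{1/2}_\loc$. Its limit is the desired solution.

(iii) Let $\varphi\in C_c^\infty(M)$. By (ii) with time reversed, there is $w\in H^{1/2}_\loc$ that vanishes for late times and solves $P_gw=\varphi$. Let $\chi$ be a cutoff supported in a chart. Then $P_g(\chi u)=[P_g,\chi]u\in H^{-1/2}$.

Let $J_\sigma$ denote convolution with $\psi_\sigma$. By Lemma \ref{Le:comm}, the commutators $[\fg,J_\sigma]\colon L^2\to H^{1/2}$ are uniformly bounded. As $\sigma\to0$ they tend to zero on test functions, hence strongly. So $P_gJ_\sigma(\chi u)\to P_g(\chi u)$ in $H^{-1/2}$. Testing the equation for $w$ against $J_\sigma(\chi u)$ and passing to the limit gives
\[
\int\chi u\,\varphi=\langle[P_g,\chi]u,w\rangle .
\]
Sum over cutoffs adding up to $1$ near the compact intersection of the supports of $u$ and $w$. This yields $\int u\varphi=0$.

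(iv) We have $\G_{g_j}-\G_g=\G_g(P_g-P_{g_j})\G_{g_j}$, and $\G_g$ gains one derivative because $g$ is smooth. By (i) and \eqref{Eq:conv}, the claim holds for $s=-1/2$. Interpolation with (i) gives it for all $s<1/2$.
\end{proof}

\section{Sharpness}\label{Sec:sharp}

Let $n\geq3$, and write $x'=(y,z)\in\R^{n-1}\times\R$. Both examples are thin strings along the $z$-axis. We build them at thickness $1$ and then shrink them by a factor $\rho$. Their curvature therefore has to be checked for $|y|\lesssim1/\rho$.

By solving a radial Poisson equation, fix a smooth function $\phi\geq0$ on $\R^{n-1}$ with
\begin{equation}\label{Eq:phi}
\phi=|y|^2\ \textnormal{ for }|y|\leq1,\qquad\Delta\phi\gtrsim\langle y\rangle^{-3/2},\qquad|\p^j\phi|\lesssim\langle y\rangle^{1/2-j}\ \textnormal{ for }j\leq2 .
\end{equation}
Here $\langle y\rangle:=(1+|y|^2)^{1/2}$. Let $\chi(y)$ be a cutoff equal to $1$ for $|y|\leq2$ and supported in $\{|y|\leq3\}$. Let $\chi_0(y)$ be a cutoff equal to $1$ for $|y|\leq1/2$ and supported in $\{|y|<1\}$. Let $\Theta$ be a smooth step function passing from $0$ to $1$ within $(0,1)$.

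\subsection{Resonance in a string of dust}
The string traps a Gaussian mode, as in the examples of Smith and Sogge \cite{SS}. Its positive curvature leaves room for the resonant oscillation of \cite{CDS}.

\begin{proof}[Proof of Theorem \ref{Th:sharp} \textnormal{(i)}]
We may assume $\alpha\geq1/2$. For a large fixed $N$ and a parameter $\nu\to\infty$, put
\[
\omega:=\nu^N,\qquad\e:=\nu^2/\omega^2,\qquad\gamma:=\e/(\nu\omega),\qquad\rho:=\gamma/\sqrt\nu .
\]
Then $\e\rho^{-\alpha}=\nu^{2-\alpha/2-N(2-3\alpha)}\to0$.

\step{1}{The metric} The function
\begin{equation}\label{Eq:A}
A(t):=\exp\Big[\gamma t+\frac\gamma{2\omega}\sin2\omega t\Big]\cos\omega t
\end{equation}
solves $A''+\omega^2(1+p)A=0$, where $p:=(4\gamma/\omega)\sin2\omega t-(4\gamma^2/\omega^2)\cos^4\omega t$. Define $g$, in the coordinates $(t,y,z)$, by
\[
\fg:=\operatorname{diag}(-q,1,\dots,1,1+\chi qp),\qquad q:=1+(n-1)\nu/\omega^2-\e\phi(y).
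\]
The term $\chi qp$ has $C^2$ norm $O(\e/\nu)$. So the shrunken metrics converge to $\eta$ in $C^\alpha(\Omega)$.

By \eqref{Eq:nonlin}, \eqref{Eq:E}, and \eqref{Eq:phi}, the Einstein tensor of $g$ is
\[
\tfrac12\,\e\,\Delta\phi\,\big(\mathrm{d}t\otimes\mathrm{d}t+o(1)\big),
\]
uniformly for $|y|\lesssim1/\rho$. The tensor $\mathrm{d}t\otimes\mathrm{d}t$ is positive on pairs of future causal vectors. The corresponding Ricci tensor $\mathrm{d}t\otimes\mathrm{d}t+\eta/(n-1)$ has positive trace, and is positive on causal vectors since $n\geq3$. These conditions are open, so $g$ satisfies all the stated curvature conditions for large $\nu$.

\step{2}{The growing mode} A direct computation shows that
\[
U:=A(t)\,e^{-\nu|y|^2/2}\cos\omega z
\]
solves $P_gU=0$ for $|y|\leq1$. Put $u:=\Theta(t)\chi_0(y)U$. Then $P_gu$ is supported where $t\leq1$ or $|y|\geq1/2$. For $t\leq1/\rho$ we have $e^{\gamma t-\nu/8}\leq1$. So for these times, every $C^k$ norm of $P_gu$ is bounded by a power of $\nu$.

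Now shrink by $\rho$. Let $f_\nu$ be $P_gu$ times a fixed cutoff in $C_c^\infty(Q)$ that equals $1$ on $\{|t|\leq1/5,\ |x'|\leq3/4\}$. By finite speed of propagation, $\G_gf_\nu=u$ on $\{t\leq1/5,\ |x'|\leq1/4\}$. Let $\varphi_\nu$ be $\cos(\omega t/\rho)\cos(\omega z/\rho)$ times a fixed nonnegative bump in $\{1/10<t<1/5,\ |x'|<1/4\}$ centered on $\{y=0\}$. Then
\[
\int\varphi_\nu\,\G_gf_\nu\geq\nu^{-C}e^{\sqrt\nu/10},
\]
while every $C^k$ norm of $f_\nu$ and $\varphi_\nu$ is bounded by a power of $\nu$.

The bilinear forms $(f,\varphi)\mapsto\int\varphi\,\G_gf$ are thus not equicontinuous on the test functions supported in a fixed compact subset of $Q$. By the Banach--Steinhaus theorem, they are unbounded on some fixed pair.
\end{proof}

\begin{remark}\label{Re:scal}
The Ricci bound in Theorem \ref{Th:main} cannot be dropped. The metrics
\[
-\mathrm{d}t^2+(1+p)^{-1}\mathrm{d}x_1^2+(1+p)\,\mathrm{d}x_2^2+\mathrm{d}x_3^2+\dots+\mathrm{d}x_n^2
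\]
have nonnegative scalar curvature and carry the solution $A(t)\cos\omega x_1$, with $A$ as in \eqref{Eq:A}. For any $\alpha<1$, take $\gamma=\omega^{(1-\alpha)/2}$ and let $\omega\to\infty$. This is the original mechanism of \cite{CDS}.
\end{remark}

\subsection{A null shell with pressure}
A null shell with pressure \cite{BI} is compatible with the Ricci bound, but has very negative scalar curvature. It stretches a wave on one side and compresses it on the other. We place such a shell in a hollow string. The resulting growth of the $H^{1/2}$ norm is familiar from the theory of quasisymmetric maps \cite{BA}.

\begin{proof}[Proof of Theorem \ref{Th:sharp} \textnormal{(ii)}]
Use the null coordinates $r=(t-z)/\sqrt2$ and $s=(t+z)/\sqrt2$. Fix a large $T$. For $\e\to0$ put $\lambda:=\e^{-3/2}$ and $\rho:=\e/T$.

\step{1}{The metric} Choose smooth functions as follows.
\begin{itemize}
\item The function $\phi_0(y)$ is subharmonic, vanishes for $|y|\leq1$, and obeys the inequalities in \eqref{Eq:phi} for $|y|\geq2$.
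\item The function $\vartheta(r)\geq0$ vanishes for $|r|\leq1/2$ and equals $1$ for $|r|\geq1$. Being nonnegative, it satisfies $|\vartheta'|^2\lesssim\vartheta$.
\item For $|r|\leq1$, the function $k(r)$ is $r^2$ plus an even mollification of $|r|$ at scale $1/\lambda$. For $|r|\geq1$ it is independent of $\lambda$, and for $|r|\geq2$ it is constant.
\end{itemize}
With a small constant $\beta>0$ and a large constant $M$, put
\begin{align*}
\Phi&:=\phi_0+\beta\chi\,(k+\beta\vartheta|y|^2)+\e^{7/4}\phi,\qquad\Psi:=M\phi,\\
g&:=-2\,\mathrm{d}r\,\mathrm{d}s+\mathrm{d}y^2-\e\,\Phi\,\mathrm{d}s^2-\e\,\Psi\,\mathrm{d}r^2 .
\end{align*}
After shrinking by $\rho$, we have $\|g-\eta\|_{C^\alpha(\Omega)}\lesssim\e^{1-\alpha}T$ for $1/2\leq\alpha<1$.

\step{2}{Its Ricci curvature} Let $\ell$ and $\underline\ell$ be the future null vectors tangent to the surfaces $\{y=\mathrm{const}\}$ that are close to $\p_s$ and $\p_r$. Normalize them by $\mathrm{d}s(\ell)=1$ and $g(\ell,\underline\ell)=-1$. A future causal vector has the form $V=a\ell+b\underline\ell+Y$ with $a,b\geq0$ and $|Y|^2\leq2ab$. By \eqref{Eq:lin}, the linear part of $\Ric_g(V,V)$ is
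\begin{equation}\label{Eq:shell}
\frac\e2\,\big[a^2\Delta\Phi+b^2\Delta\Psi+2ab\,\p_r^2\Phi+2a\,Y\cdot\nabla_y\p_r\Phi\big].
\end{equation}

In the core $\{|r|\leq1,\ |y|\leq2\}$ we have
\[
\Delta\Phi\geq\beta^2\vartheta+c\,\e^{7/4},\qquad\p_r^2\Phi\geq\beta,\qquad|\nabla_y\p_r\Phi|\lesssim\beta^2\sqrt\vartheta .
\]
For small $\beta$ the last term of \eqref{Eq:shell} is absorbed, and \eqref{Eq:shell} is $\gtrsim\e^{11/4}a^2+\e(ab+b^2)$. Outside the core, $\Delta\Phi\gtrsim\langle y\rangle^{-3/2}$. The function $\p_r^2\Phi$ is bounded from below, $\nabla_y\p_r\Phi$ is bounded, and both vanish for $|y|\geq3$. For large $M$, \eqref{Eq:shell} is therefore $\gtrsim\e\langle y\rangle^{-3/2}(a^2+b^2)$ there.

For the nonlinear terms, use the Gauss--Codazzi equations of the surfaces $\{y=\mathrm{const}\}$. Second derivatives in $r$ enter only through their Gauss curvature, which contributes $\e\,ab\,\p_r^2\Phi\,(1+O(\e^2))+O(\e^3)\,ab$. This does not affect the above lower bounds. All other nonlinear terms are $O(\e^2\langle y\rangle^{-1})|V|^2$, which is negligible outside the core.

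In the core we need one more observation. The component $\Ric_g(\ell,\ell)$ contains no derivative in $r$, and every term of $\Ric_g(\ell,Y)$ contains exactly one. By covariance under the boosts $(r,s)\mapsto(r/\sigma,\sigma s)$, every term in their expansions has one more factor $\Phi$ than factors $\Psi$. So these two components have no quadratic terms. The nonlinear error in the core is thus $O(\e^3a^2+\e^2(ab+b^2))$. We conclude that $\Ric_g(V,V)\geq0$ for small $\e$.

\step{3}{The wave} From now on we use the shrunken coordinates, and put $\Lambda:=\lambda/\rho$. Fix a nonzero $F_0\in C_c^\infty((1,2))$, and for $0\leq s\leq1$ define
\[
F(s,\xi):=F_0\big(T^{-1}\log|\xi|+\tfrac12\beta s\operatorname{sgn}\xi\big),\qquad u:=\Theta(Ts)\,\chi_0(y/\rho)\,F(s,\Lambda r).
\]
Extend $u$ by zero to $s\leq0$. On its support, $1\leq|\Lambda r|\leq e^{3T}$ and $\e\Phi=\beta T|r|+O_T(\e^{11/4})$. The leading part of $P_g$ there is $-\p_r(2\p_s-\beta T|r|\p_r)$, which annihilates $F(s,\Lambda r)$.

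The largest remaining terms have size $O_T(\e^{11/4}\Lambda^2)$ and $O_T(\rho^{-2})$. Hence
\[
P_gu=-2T\,\Theta'(Ts)\,\chi_0(y/\rho)\,\p_r[F(s,\Lambda r)]+O_T(\e^{1/4}\Lambda).
\]
The error is supported in $\{|r|\leq e^{3T}/\Lambda,\ |y|\leq\rho\}$. For fixed $s$ and $y$, its $H^{-1/2}(\mathrm{d}r)$ norm is therefore $O_T(\e^{1/4}\sqrt{\log\Lambda})$, which tends to $0$.

Substitute $\xi=\pm e^\sigma$ in the double integral defining the seminorm $\|F(s,\cdot)\|_{\dot H^{1/2}}^2$. The kernel becomes $\frac14\sinh^{-2}((\sigma-\sigma')/2)$ for equal signs and $\frac14\cosh^{-2}((\sigma-\sigma')/2)$ for opposite signs. It follows that
\[
c\,Ts^2-C/T\leq\|F(s,\cdot)\|_{\dot H^{1/2}}^2\leq C\,(Ts^2+1/T).
\]

Let $f$ be $P_gu$ times a cutoff in time that equals $1$ for $t\leq1/2$ and vanishes for $t\geq3/5$. Then $f\in C_c^\infty(Q)$, and $\G_gf=u$ for $t\leq1/2$. Estimate both norms using the variable $r$ alone. The main term of $f$ lives where $s\leq1/T$, while $u$ is present for $1/4\leq s\leq1/2$. For small $\e$ this gives
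\[
\|f\|_{H^{-1/2}}^2\lesssim\rho^{n-1},\qquad\|\G_gf\|_{H^{1/2}(\Omega\cap\{t<2\})}^2\gtrsim T\rho^{n-1},
\]
with constants independent of $T$. Finally take $T=j$, and $\e\leq e^{-j}$ sufficiently small.
\end{proof}

\end{document}
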